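# The hard Lefschetz property and $K$-theoretic Gromov–Witten invariants of monotone symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed monotone symplectic manifold has the hard Lefschetz property if it carries a Hamiltonian circle action with isolated fixed points, or if its small quantum cohomology is generically semisimple. This answers questions of Karshon and Tolman for monotone manifolds of every dimension, and in particular whenever $b_2=1$. The proof uses the theory of weights over finite fields. The geometric input is the integrality of $K$-theoretic Gromov–Witten invariants defined by global Kuranishi charts. From it we construct an overconvergent Frobenius structure, in all Novikov variables, on the quantum connection of any closed monotone symplectic manifold. The one-variable case is a conjecture of Bai, Pomerleano and Seidel.

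## 1. Introduction

A closed symplectic $2n$-manifold $(X,\omega)$ has the *hard Lefschetz property* if $[\omega]^i:H^{n-i}(X;\mathbb R)\to H^{n+i}(X;\mathbb R)$ is an isomorphism for every $i$. Karshon asked whether this is forced by a Hamiltonian circle action with isolated fixed points. Tolman asked whether at least the resulting inequalities
$$b_0\le b_2\le\dots\le b_{2\lfloor n/2\rfloor}\tag{1.1}$$
hold [JHKLM]. Using the localisation formula, (1.1) was proved in dimension eight in [CK], and for index-increasing moment maps in [Ch]. In algebraic geometry the Lefschetz property comes either from Hodge theory or from the weights of Frobenius [De], and neither applies directly to a symplectic manifold. We make the second available for monotone manifolds, using the integer-valued invariants which Abouzaid, McLean and Smith obtained from global Kuranishi charts [AMS2].

Throughout, $X$ is closed, connected and monotone, with $c_1=[\omega]$.

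- In Section 3 we study the twisted sectors of global charts for two-pointed spheres. We bound their dimensions and compare those related by a cyclic cover.

- In Section 4 we form a $K$-theoretic fundamental solution $T(q)$, and relate its expansion at a $p$-th root of unity to its expansion at $1$. For projective varieties, a relation of this kind is due to Givental and Tonita [GT], whose decomposition of a symmetric curve into a stem and arms we borrow.

- In Section 5 we show that the quantum connection has an overconvergent Frobenius structure whose constant term is given by the $p$-adic Gamma class. In one Novikov variable this is [BPS, Conjecture 1.2], proved there for toric Fano varieties and Grassmannians. Calabi–Yau threefolds are studied in [BLP].

- In Section 6 we deduce that **$X$ has the hard Lefschetz property if it admits a Hamiltonian circle action with isolated fixed points, or if its small quantum cohomology is generically semisimple.** (For other applications of Gromov–Witten theory to Hamiltonian actions, see [Ho].)

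The principal statements are Theorem 5.2, Theorem 6.7 and Corollary 6.8.

Two features of the argument deserve comment. First, integrality enters through the maximum principle on a $p$-adic disc in the variable $q$. Frobenius structures were obtained as limits of $q$-deformations, for hypergeometric equations, by Smirnov [Sm], using Koblitz's Gamma function [Ko]. Second, the Lefschetz operator appears as the local monodromy of a pure isocrystal. For projective space this is the familiar description of Kloosterman sheaves [Kz].

**Remark 1.1.** Monotonicity is used to control the twisted sectors, and to make the quantum connection algebraic. We do not settle the questions of Karshon and Tolman without it.

**Example 1.2.** Suppose a Hamiltonian circle action on a closed symplectic $12$-manifold has isolated fixed points, exactly one of which has index $2$. By Corollary 6.8, it has at least as many fixed points of index $6$ as of index $4$.

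## 2. Background and coefficients

### 2.1. The quantum connection

Let $H=H^{\rm ev}(X;\mathbb Q)$, with scalars extended as needed. Degrees and dimensions are complex ones, and $\theta$ is the operator equal to $j$ on $H^{2j}$. For $\beta\in H_2=H_2(X;\mathbb Z)/\text{torsion}$, put $|\beta|=c_1\cdot\beta$. Our series in the monomials $Q^\beta$ have finitely many terms for each value of $|\beta|\ge0$. For a scalar $c$, the symbols $cQ$ and $cQ^p$ denote the substitutions $Q^\beta\mapsto c^{|\beta|}Q^\beta$ and $Q^\beta\mapsto c^{|\beta|}Q^{p\beta}$.

Quantum multiplication [MS] by $L\in H^2$ is
$$L*\;=\;L+\sum_\beta (L\cdot\beta)\,Q^\beta A_\beta ,$$
where $A_\beta$ is given by the two-point invariants and has degree $1-|\beta|$. Finitely many $A_\beta$ are non-zero, and we write $\mathsf{Eff}$ for the monoid generated by those $\beta$. Put $\partial_LQ^\beta=(L\cdot\beta)Q^\beta$. There is a unique series $S=1+\cdots$ with
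$$\partial_LS=(L*)S-SL\qquad\text{for all }L.\tag{2.1}$$
It is supported on $\mathsf{Eff}$, and is already determined by the equation for $L=c_1$.

Quantum cohomology is *generically semisimple* if $(H,*)$ is semisimple after substituting $Q^\beta=\chi(\beta)$ for some character $\chi:H_2\to\mathbb C^*$.

**Lemma 2.1** (Dubrovin [Du]). *At a semisimple point, the diagonal block of $\theta-n/2$ on each eigenspace of $c_1*$ vanishes.*

*Proof.* Write $c_1=\sum\alpha_ie_i$ in terms of the primitive idempotents. These are orthogonal and $\theta-n/2$ is skew-adjoint, so its diagonal entries vanish.

Let $C$ be the four-point function and $i\ne j$. The grading and divisor axioms, applied to $e_i*e_i=e_i$, give $(\theta e_i,e_j)=-C(e_i,e_i,e_j,c_1)$. The derivative of associativity gives $C(e_i,e_j,e_k,\cdot)=0$ for distinct $i,j,k$. Since $C(\cdot,\cdot,\cdot,1)=0$, we find $(\theta e_i,e_j)=(\alpha_j-\alpha_i)C(e_i,e_i,e_i,e_j)$. ∎

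### 2.2. Orbifold $K$-theory

Let $M$ be a compact orbispace presented by a smooth stably complex global Kuranishi chart, with virtual tangent bundle $\mathbb T$. Multiplying by the $K$-theoretic Euler class of the obstruction bundle, and taking the invariant index, assigns an integer $\chi(M,\mathcal V)$ to each equivariant virtual bundle $\mathcal V$ on the chart [AMS2, §§2.3, 3.4].

The inertia space $I$ consists of pairs $(x,\gamma)$ with $\gamma\in\operatorname{Aut}(x)$. The fixed loci of the chart are charts for $I$, and define a rational virtual class $[I]$. On $I$, a bundle $\mathcal V$ splits into eigenbundles $\mathcal V_\lambda$. Put $\operatorname{ch}_\gamma\mathcal V=\sum\lambda\operatorname{ch}\mathcal V_\lambda$. Let $\operatorname{Td}_\gamma$ be the multiplicative class which sends a Chern root $x$ of $\mathcal V_\lambda$ to $x/(1-e^{-x})$ if $\lambda=1$, and to $1/(1-\lambda^{-1}e^{-x})$ otherwise. Kawasaki's theorem [Ka], applied to the compactly supported Euler class, reads
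$$\chi(M,\mathcal V)=\int_{[I]}\operatorname{ch}_\gamma(\mathcal V)\operatorname{Td}_\gamma(\mathbb T).\tag{2.2}$$

### 2.3. Isocrystals

Let $p$ be an odd prime, $\operatorname{val}p=1$ and $\pi^{p-1}=-p$. Fix an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$.

By an *$F$-isocrystal* we mean an overconvergent $F$-isocrystal on $\mathbb G_m$ over $\mathbb F_{p^f}$. This is a finite free module with connection over the ring of Laurent series converging on some annulus $\rho^{-1}<|t|<\rho$, with a horizontal isomorphism $\mathsf F$ from its pullback under $t\mapsto t^{p^f}$. Coefficients lie in a finite extension of $\mathbb Q_p$, which we enlarge freely.

A number has *weight* $w$ if its complex absolute value is $p^{fw/2}$. An $F$-isocrystal is *pure* of weight $w$ if its Frobenius eigenvalues at each closed point of degree $e$ have absolute value $p^{efw/2}$. We use the following results.

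**(F1)** Every $F$-isocrystal has an increasing filtration whose successive quotients are pure, of strictly increasing weights ([Ab], [La], [AC]; see [Ke2, §§9–10]).

**(F2)** Suppose the connection is $t\partial_t-A(t)$, where $A$ and $\mathsf F^{\pm1}$ are power series and $A(0)$ is nilpotent. If the $F$-isocrystal is pure of weight $w$, then the eigenvalues of $\mathsf F(0)$ on the $i$-th graded piece of the monodromy filtration of $A(0)$ have weight $w+i$ [Cr2, Theorem 10.8].

**(F3)** Let $R(\rho)\le\rho$ be the radius of convergence of the solutions at the generic point of $|t|=\rho$. Then $\log R$ is concave in $\log\rho$ wherever the connection is defined, and $R(1)=1$ for an $F$-isocrystal [Ke1, Chapters 11, 17].

**(F4)** Up to a constant twist, a rank one $F$-isocrystal comes from a character of the fundamental group, and its irregularities are the Swan conductors of that character [Cr1], [Ts].

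Suppose that an $F$-isocrystal of rank one is unipotent at $0$, and that $R(\rho)\ge1$ for $\rho$ slightly larger than $1$. Its character is then unramified at $0$ with Swan conductor at most $1$ at infinity. Up to a constant it is therefore the Artin–Schreier character of a linear function. Concretely, there are constants $c$ and $a=a^{p^f}$, and a generator $w$, such that
$$e^{\pi at}w\ \text{ is horizontal},\qquad \mathsf Fw=c\,e^{\pi a(t-t^{p^f})}w.\tag{2.3}$$
This $F$-isocrystal has the weight of $c$.

## 3. Global Kuranishi charts for two-pointed spheres

### 3.1. Charts for families of curves

Fix a compatible almost complex structure $J$. Consider a flat family $\mathcal C\to\mathfrak B=[B/G_{\mathbb C}]$ of genus zero nodal curves, where $G$ is compact and $B$ is a smooth quasi-projective variety or orbifold. The components of the fibres carry integer labels, which add when nodes are smoothed.

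Let $Z$ be the space of pairs $(b,u)$, where $u:\mathcal C_b\to X$ is $J$-holomorphic and has the labels as its Chern numbers. We only consider families for which $G_{\mathbb C}$ acts properly on $Z$, with finite stabilisers and compact quotient $M(\mathcal C)$. Slices and a partition of unity [Pa] then give a $G_{\mathbb C}$-equivariant map $\mu:Z\to G_{\mathbb C}/G\cong i\mathfrak g$, and $\mu^{-1}(0)/G=M(\mathcal C)$. The map $\mu$ takes the place of the unitary framings of [AMS2].

Choose a $G$-representation $V$ and an equivariant linear map $\nu$ from $V$ to the $TX$-valued fibrewise $(0,1)$-forms on $\mathcal C\times X$, supported away from special points. The *thickening* is
$$\mathcal T=\{(b,u,e)\;:\;\bar\partial_Ju+\nu(e)=0\}.$$
Extend $\mu$ to a $G$-equivariant map on $\mathcal T$. We use the following facts from [AMS2, §§4.4, 4.5, A.1] and [AMS1].

For large $V$, the linearised equation is surjective along the compact set $Z\cap\mu^{-1}(0)$. Near this set, $\mathcal T\to B$ is a topological submersion with an equivariant fibrewise $C^1_{loc}$ structure. Hence $(G,\mathcal T,V\oplus i\mathfrak g,(e,\mu))$ is a topological global chart for $M(\mathcal C)$, and its complex orientation defines a rational class $[M(\mathcal C)]$. If $B$ is a variety, a stabilisation of the chart is smooth and stably complex, with
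$$\mathbb T=T\mathfrak B+\operatorname{ind}(u^*TX).$$

**Lemma 3.1.** *The class $[M(\mathcal C)]$ depends only on $\mathcal C\to\mathfrak B$. Moreover:*

1. *Restricting the family to a smooth divisor in $\mathfrak B$ gives the Gysin pullback of the class.*
2. *If $\mathfrak B'\to\mathfrak B$ is a proper quasi-finite map of degree $k\in\mathbb Q$ between smooth quotient stacks, the class of the pulled back family pushes forward to $k[M(\mathcal C)]$.*
3. *Gluing two families along marked points gives the Gysin pullback of the product class along the diagonal of $X$.*

*Proof.* The thickening for $V$ is the zero set of the fibrewise submersion $e'$ on the thickening for $V\oplus V'$. So the class is independent of $V$. Two choices of $\mu$ are joined along geodesics of $G_{\mathbb C}/G$, and this homotopy has compact zero set.

Two presentations of $\mathfrak B$ are dominated by $B_1\times_{\mathfrak B}B_2$, with group $G_1\times G_2$. The pullback of $\mathcal T_1$ to it is a principal $G_{2,\mathbb C}$-bundle over $\mathcal T_1$, to which we extend $\mu_2$ equivariantly for $G_{2,\mathbb C}$. The zero set of $\mu_2$ is a principal $G_2$-bundle over $\mathcal T_1$, so the class is unchanged.

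For (1) and (2), pull back the thickening and use that $\mathcal T\to B$ is locally a product. For (3), enlarge $V$ until evaluation at the marked point is a fibrewise submersion. The fibre product of the two thickenings is then a thickening for the glued family. ∎

### 3.2. Split curves

For $d\ge1$, let $\mathfrak M_d$ be the stack of two-pointed genus zero curves with non-negative labels of sum $d$, in which components labelled $0$ have at least three special points. It is the quotient by $PGL_{d+1}$ of the smooth variety of degree $d$ stable maps spanning $\mathbb P^d$.

Its universal curve gives a chart for the space $M_d$ of two-pointed stable maps to $X$ with $|\beta|=d$. The virtual tangent bundle $\mathbb T_d$ has rank $n-1+d$. The class $[M_d]$ computes the usual $A_\beta$, because for generic $J$ the simple spheres are regular and the remaining maps sweep out a set of smaller dimension in $X\times X$.

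The *chain* of a curve is the union of the components on the path between its marked points. For $0<j<d$, let $D_j\cong\mathfrak M_j\times\mathfrak M_{d-j}$ be the smooth divisor on which a node of the chain cuts off total label $j$ on the side of the first point. With $L_1,L_2$ the cotangent lines, put
$$x_j=L_1^{-1}(D_1+\dots+D_{j-1}),\qquad \xi_j=c_1(x_j)\qquad(1\le j\le d),$$
and $\delta_j=\xi_{j+1}-\xi_j=[D_j]$. Define
$$W_d=\mathbb T_d-\operatorname{ev}_1^*TX+1-\sum_j(\mathcal O(D_j)-1).$$

**Lemma 3.2.** *We have $x_d=L_2$. On $D_j$, the list $(x_1,\dots,x_d)$ is the concatenation of the lists of the two factors, and $W_d=W_j+W_{d-j}$. On $M_d$,*
$$\operatorname{ev}_2^*c_1=\operatorname{ev}_1^*c_1-(\xi_1+\dots+\xi_d).\tag{3.1}$$

*Proof.* The first claim is the standard isomorphism $L_1\otimes L_2\cong\mathcal O(\sum D_j)$. The second follows because the normal bundle of $D_j$ is the product of the two tangent lines at the node. The normalisation sequence gives $\mathbb T_d=\mathbb T_j+\mathbb T_{d-j}-\operatorname{ev}^*TX+\mathcal O(D_j)$ on $D_j$, with evaluation at the node. This proves the third.

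Let $\sigma_1,\sigma_2$ be the marked sections of the universal curve. Each boundary divisor determines a divisor $C'$ in the universal curve, namely the side of the node away from $\sigma_1$. Let $d(C')$ be its total label. The class $d\sigma_1-\sum d(C')C'$ has the same degree as $u^*c_1$ on every component of every fibre. The fibres are simply connected, so the difference is rationally pulled back from $M_d$. The former class restricts to $d\xi_1$ on $\sigma_1$ and to $-\sum(d-j)\delta_j$ on $\sigma_2$. Subtracting gives (3.1). ∎

### 3.3. Twisted sectors

Let $I_d$ be the inertia space of $M_d$. It lies over the smooth stack of pairs $(C,\gamma)$, with $C\in\mathfrak M_d$ and $\gamma$ an automorphism of finite order.

**Lemma 3.3.** *The class $[I_d]$ is the virtual class of the family of quotient curves $C/\gamma$.*

*Proof.* For $g\in G$, the fixed locus $\mathcal T^g$ consists of triples with $b\in B^g$, $e\in V^g$ and $u$ invariant. Invariant holomorphic maps are the same as holomorphic maps from the quotient curve.

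By unique continuation, we can choose perturbations $V'$ for the quotient family which are supported away from the branch points. Pull them back, and thicken $\mathcal C|_{B^g}$ using $V\oplus V'$. The fixed locus of this thickening contains $\mathcal T^g$ as $\{e'=0\}$, and contains the thickening of the quotient family as $\{e=0\}$. Both are cut out transversely, since the invariant part of the linearised operator has the same kernel and index as the operator on the quotient. The same identification for complex linear operators matches the orientations. ∎

**Lemma 3.4.** *The virtual dimension of $I_d$ at $(u,\gamma)$ is at most $n-1+\bar d$, where $\bar d$ is the Chern number of the induced map on $C/\gamma$. If $\gamma\neq\mathrm{id}$, then $\bar d<d$.*

*Proof.* The index on $C/\gamma$ is $n+\bar d$. So we must show that the stack of pairs has dimension at most $-1$ at $(C,\gamma)$.

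Call a node *balanced* if its stabiliser acts trivially on its smoothing parameter. Each orbit of balanced nodes contributes $1$ to the dimension. Each component of $C/\gamma$ contributes $k-3$, where $k$ counts its points which are nodes, markings or branch points. As $C/\gamma$ is a tree with two markings, the total is $s-s'-1$. Here $s$ counts the branch points which are neither nodes nor markings, and $s'$ counts the orbits of unbalanced nodes.

A branch point counted by $s$ lies on a component off the chain, whose other branch point is the node leading towards the chain. If this node is balanced, it is also a branch point of the next component. That component is again off the chain, because the branch points of a chain component lie on the path between the markings. Continuing, we reach an unbalanced node. Each component has at most two branch points, so the walk can be retraced from its end. Hence $s\le s'$.

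If $\bar d=d$, monotonicity shows that $\gamma$ is the identity on all non-constant components. Stability then gives $\gamma=\mathrm{id}$. ∎

On $I_d$ we write $x_j$ also for $\operatorname{ch}_\gamma(x_j)=\lambda_je^{\xi_j}$. Let $I_d^\lambda$ be the open and closed subset on which every $\lambda_j$ equals $\lambda$. There $\gamma$ rotates all components of the chain through the same angle. If $\lambda$ has order $m$, then $I^\lambda_d$ is empty unless $m\mid d$, and Lemma 3.4 gives
$$\operatorname{vdim}I^\lambda_d\le n-1+d/m.\tag{3.2}$$

We need notation for insertions at nodes. In $R_d=H^{\otimes(d+1)}[[\xi_1,\dots,\xi_d]]$, write $a_j$ for $a\in H$ placed in slot $j\in\{0,\dots,d\}$. Let $P_d$ be the closed subring generated by the $\xi_j$ and all $a_0$, $a_d$ and $\delta_ja_j$.

Send $a_0,a_d$ to $\operatorname{ev}_1^*a,\operatorname{ev}_2^*a$, and send $\delta_ja_j$ to the Gysin image from $D_j$ of $a$ evaluated at the node. This defines a ring map $P_d\to H^*(I_d^\lambda)$. Indeed, $P_d$ is the completed tensor product of $H^{\otimes2}[[\xi_1]]$ with the rings $\mathbb C\oplus\delta_jH[[\delta_j]]$, on each of which multiplicativity is the self-intersection formula.

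### 3.4. Cyclic covers

Let $\zeta$ be a primitive $p$-th root of unity, and put $\mathsf c=\operatorname{ch}(TX)-n$.

**Proposition 3.5.** *There is a correspondence $I^\zeta_{pd}\leftarrow\tilde I\to I^1_d$, with a rational class on $\tilde I$ which pushes forward to $[I^\zeta_{pd}]$ and to $\frac1p[I^1_d]$. It matches curve classes $p\beta$ with $\beta$, and respects evaluation at the markings and chain nodes. Writing bars for pullbacks from $I^1_d$, we have $\bar D_i=pD_{pi}$ and $\bar\xi_i=p\eta_i$, where $\eta_i=\xi_{pi}$.*

*The eigenbundles of $W=W_{pd}$ and $\bar W=\bar W_d$ satisfy $\operatorname{ch}W_\lambda=\operatorname{ch}\bar W_{\lambda^p}$ if $\lambda^p\ne1$, and*
$$\operatorname{ch}W_{\zeta^k}=\operatorname{ch}\bar W_1+\sum_{i=1}^d(\mathsf c_i-\mathsf c_{i-1})\frac{e^{k\eta_i}-1}{1-e^{p\eta_i}}\qquad(0\le k<p).\tag{3.3}$$

*Proof.* Let $\mathfrak B^\zeta$ and $\mathfrak B^1$ be the underlying stacks of pairs $(C,\gamma)$, and put $m=p$ and $m=1$ respectively. The *stem* $\Sigma$ is the largest connected subcurve containing the chain on which $\gamma^m$ is the identity. The trees attached to it are the *arms*. Their attaching nodes are unbalanced, so this decomposition is constant in families. For $m=p$, the action of $\mathbb Z/p$ on $\Sigma$ is free away from the markings and chain nodes, and the arms fall into orbits of length $p$.

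Let $\tilde{\mathfrak B}\to\mathfrak B^\zeta$ parametrise the choice of one arm from each orbit. Where there are $a$ orbits, this is a covering of degree $p^a$. Attach the chosen arms to $\bar\Sigma=\Sigma/\gamma$, and let $\bar\gamma$ be the identity on $\bar\Sigma$ and $\gamma^p$ on the arms. This defines a map $\tilde{\mathfrak B}\to\mathfrak B^1$.

To recover $(C,\gamma)$ with its chosen arms, one needs exactly an admissible cyclic cover of $\bar\Sigma$ branched at the markings, and lifts of the $a$ attaching points. A smooth $\bar\Sigma$ has one such cover, with automorphism group $\mathbb Z/p$. So the map is proper and quasi-finite of degree $p^{a-1}$.

The two families of quotient curves agree over $\tilde{\mathfrak B}$. Let $\tilde I$ be their space of maps, with $p^{-a}$ times its virtual class. Lemmas 3.1 and 3.3 give the pushforwards. The cotangent lines, and the smoothing parameters of chain nodes, are raised to the $p$-th power on passing to $\bar\Sigma$. This gives the formulas for $\bar D_i$ and $\bar\xi_i$.

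Now normalise the attaching nodes. This writes $W$ as the same expression for the prestable two-pointed curve $\Sigma$, plus one term for each arm. That term accounts for moving and smoothing the node, and for deforming the arm and its map. The sum of the arm terms of $W$ is induced from $\langle\gamma^p\rangle$ to $\langle\gamma\rangle$ from the corresponding sum for $\bar W$. Its $\lambda$-eigenbundle is therefore the $\lambda^p$-eigenbundle of the latter. It remains to prove (3.3) for the stem, where
$$W=\big(\operatorname{ind}(u^*TX)-\operatorname{ev}_1^*TX\big)-\big(\operatorname{ind}(\omega_{\log}^{-1})-1\big)+\mathcal N .$$
Here $\omega_{\log}$ is the dualising sheaf twisted by the markings, and $\mathcal N$ is the pushforward of the smoothing line from the locus of nodes off the chain. Those nodes are permuted freely, so every eigenbundle of $\mathcal N$ has the Chern character of $\bar{\mathcal N}$.

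Both $u^*TX$ and $\omega_{\log}^{-1}$ are pulled back from their counterparts on $\bar\Sigma$. Consider any bundle $\mathcal V$ pulled back from $\bar\Sigma$. To compute its index we may deform the operator to a complex linear one which is standard near the nodes. The family is then pulled back from the smooth algebraic stack of bundles on the curves $\bar\Sigma$ over $\tilde{\mathfrak B}$, so we may compute there.

The invariant part of $\operatorname{ind}\mathcal V$ is the index on $\bar\Sigma$. For $p\nmid j$, put $y_i=\zeta^je^{\eta_i}$. The fixed loci of $\gamma^j$ are the two markings, with conormal lines $y_1^{-1}$ and $y_d$, and the chain nodes, with conormal lines $y_i,y_{i+1}^{-1}$. Let $\mathsf v_0,\dots,\mathsf v_d$ be the restrictions of $\operatorname{ch}\mathcal V$ to these loci, in order along the chain. The Lefschetz–Riemann–Roch formula [BFQ] gives
$$\operatorname{ch}_{\gamma^j}\operatorname{ind}\mathcal V=\frac{\mathsf v_0}{1-y_1^{-1}}+\sum_{i=1}^{d-1}\frac{(1-y_i/y_{i+1})\,\mathsf v_i}{(1-y_i)(1-y_{i+1}^{-1})}+\frac{\mathsf v_d}{1-y_d}=\mathsf v_0+\sum_{i=1}^d\frac{\mathsf v_i-\mathsf v_{i-1}}{1-y_i}.$$
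For $\omega_{\log}^{-1}$, residues show that every $\mathsf v_i$ equals $1$. Hence $\operatorname{ch}_{\gamma^j}W=\sum_i(\mathsf c_i-\mathsf c_{i-1})/(1-y_i)$, while $\operatorname{ch}W_1=\operatorname{ch}\bar W_1$. These data determine the Chern characters of all the eigenbundles. Formula (3.3) follows from
$$\frac1{1-y_i}=\sum_{k=0}^{p-1}\zeta^{jk}\,\frac{e^{k\eta_i}-1}{1-e^{p\eta_i}}.\qquad∎$$

## 4. Quantum $K$-theory at roots of unity

### 4.1. Correlators

Weight each component of a moduli space by its monomial $Q^\beta$, and define endomorphisms of $H$ by
$$\begin{aligned}
\langle F\rangle^H_d\,a&=\operatorname{ev}_{1*}\big([M_d]\cap F\operatorname{ev}_2^*a\big),\\
\langle F\rangle^\lambda_d\,a&=\operatorname{ev}_{1*}\big([I^\lambda_d]\cap\operatorname{Td}_\gamma(W_d)\,F\operatorname{ev}_2^*a\big),\\
\langle F\rangle^K_d\,a&=\operatorname{ev}_{1*}\big([I_d]\cap\operatorname{Td}_\gamma(\mathbb T_d-\operatorname{ev}_1^*TX)\,x_1F\operatorname{ev}_2^*a\big).
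\end{aligned}$$
In the first two lines $F\in P_d$. In the third, $F$ is a function of $(x_1,\dots,x_d)$ defined near the tuples of roots of unity.

Suppose $F$ is a Laurent polynomial with integer coefficients. For $a,b\in K^0(X)$, formula (2.2) shows that $\int_X\operatorname{td}(X)\operatorname{ch}(b)\,\langle F\rangle^K_d\operatorname{ch}(a)$ has integer coefficients. So in a fixed homogeneous basis of $H$, *the matrices $\langle F\rangle_d^K$ have a common denominator $N_0$ independent of $F$ and $d$.*

**Lemma 4.1.** *Let $F$ involve the first $j$ variables and $F'$ the last $d-j$. For the first two correlators, $\langle F\,(\xi_{j+1}-\xi_j)\,F'\rangle_d=\langle F\rangle_j\langle F'\rangle_{d-j}$. The same holds for the third, with $x_{j+1}-x_j$ in place of $\xi_{j+1}-\xi_j$.*

*Proof.* The first statement follows from Lemmas 3.1–3.3. For the second, write $x_{j+1}-x_j=x_{j+1}(1-x_j/x_{j+1})$. The first factor is the $x_1$ of the second moduli space.

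Where $\lambda_j=\lambda_{j+1}$, we have $(1-x_j/x_{j+1})\operatorname{Td}_\gamma\mathcal O(D_j)=\delta_j$, which restricts the integral to $D_j$. Where $\lambda_j\ne\lambda_{j+1}$, this product is $1$, and the sector already lies in $D_j$ because the defining section of $D_j$ is invariant. In both cases we conclude by Lemma 3.1(3) and the splitting of $\mathbb T_d$ in the proof of Lemma 3.2. ∎

### 4.2. A telescoping identity

For $\bullet=H$ or $\lambda$, put
$$S^\bullet(Q,z)=1+\sum_d\Big\langle\frac1{z-\xi_d}\Big\rangle^\bullet_d,\qquad T(Q,q)=1+\sum_d\Big\langle\frac1{q-x_d}\Big\rangle^K_d .$$
Write $A\approx B$ if the coefficients of $AB^{-1}$ and $BA^{-1}$ are power series in $z$. As in [AMS2, §6.4], the next lemma rests on ordering the divisors of split curves.

**Lemma 4.2.** *We have $(S^\bullet)^{-1}=1-\sum_d\langle 1/(z-\xi_1)\rangle_d$. For any $F_0\in H[[z]]$ and $F_d\in P_d[[z]]$,*
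$$\Big(F_0+\sum_d\Big\langle\frac{F_d}{z-\xi_d}\Big\rangle_d\Big)(S^\bullet)^{-1}=F_0+\sum_d\Big\langle\sum_{j=1}^d\frac{F_j-F_{j-1}}{z-\xi_j}\Big\rangle_d.\tag{4.1}$$
*If $F_0$ is invertible and $F_j=F_{j-1}$ at $z=\xi_j$ for all $j$, the first factor is therefore $\approx S^\bullet$. The same formulas hold for $T$, with $(q,x_j)$ in place of $(z,\xi_j)$.*

*Proof.* Multiply the first factor by the proposed inverse. By Lemma 4.1, the part with $|\beta|=d$ is the correlator of
$$\frac{F_d}{z-\xi_d}-\frac{F_0}{z-\xi_1}-\sum_{j=1}^{d-1}\frac{F_j\,(\xi_{j+1}-\xi_j)}{(z-\xi_j)(z-\xi_{j+1})}.$$
This has coefficients in $P_d$, and by partial fractions in $R_d$ it equals the inner sum in (4.1). Taking all $F_j=1$ proves the formula for the inverse. ∎

**Lemma 4.3.**

1. $S^H(Q,1)=S$.
2. *For $g\in1+z\mathbb C[[z]]$, we have $S^1(gQ,z)\,g^{c_1/z}\approx S^1(Q,z)$.*
3. *For each root of unity $\lambda$, we have $T(Q,\lambda e^z)\approx S^\lambda(Q,z)$.*

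*Proof.* (1) Take $F_d=\operatorname{ev}_1^*c_1+\sum_{j\le d}(z-\xi_j)$. By (3.1), identity (4.1) becomes
$$(z\partial_{c_1}S^H+S^Hc_1)(S^H)^{-1}=c_1+\sum_d d\,\langle1\rangle^H_d=c_1*.$$

(2) Apply the lemma to $\exp(F_d\log g/z)$, with the same $F_d$.

(3) Let $F_d$ be $1$ near $(\lambda,\dots,\lambda)$ and $0$ near all other tuples. Then $F_j-F_{j-1}$ vanishes where $x_j$ is near $\lambda$. So $T\approx1+\sum\langle F_d/(q-x_d)\rangle_d^K$ at $q=\lambda e^z$. By the definition of $W_d$, the right side equals $1+\sum\langle F'_d/(z-\xi_d)\rangle^\lambda_d$, where
$$F_d'=\frac{z-\xi_d}{e^{z-\xi_d}-1}\prod_{j<d}\frac{\delta_j}{e^{\delta_j}-1}.$$
Since $F'_j=F'_{j-1}$ at $z=\xi_j$, the lemma applies once more. ∎

### 4.3. Denominators

Put $\tilde T(Q,q)=(q-1)^\theta\,T((q-1)Q,q)\,(q-1)^{-\theta}$, and let $\mathrm{Cyc}_m$ be the $m$-th cyclotomic polynomial.

**Proposition 4.4.** *The series $\tilde T$ is regular at $q=1$, with value $S$. If $|\beta|=d$, the coefficient of $Q^\beta$ in $\tilde T^{\pm1}$ becomes a matrix over $\mathbb Z[q]$ after multiplication by*
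$$N_0\prod_{m=2}^d\mathrm{Cyc}_m(q)^{\,n+\lfloor d/m\rfloor}.$$

*Proof.* Consider a matrix entry raising degree by $k$. In $\tilde T$ it is multiplied by $(q-1)^{d+k}$. A sector of virtual dimension $e$ contributes through the part of the integrand of degree $e-n+k$. The contribution vanishes if this is negative, and otherwise has a pole of order at most $e-n+k+1$. By Lemma 3.4 this number is smaller than $d+k$ unless $\gamma=\mathrm{id}$. For $\gamma=\mathrm{id}$, the leading term is the corresponding entry of $S^H(Q,1)=S$.

At a primitive $m$-th root of unity, Lemma 4.3(3) and (3.2) bound the pole order of $T^{\pm1}$ by $n+\lfloor d/m\rfloor$, and exclude a pole if $m>d$. There are no other finite poles, so the product in question is a polynomial. The expansion of $T^{\pm1}$ at $q=\infty$ has coefficients $\langle x_d^i\rangle_d^K$ or $-\langle x_1^i\rangle^K_d$, which have denominator $N_0$. Hence the polynomial is integral. ∎

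### 4.4. Expansion at a $p$-th root of unity

Put $[p]_q=(q^p-1)/(q-1)$, $q=\zeta e^z$ and $\ell_k(h)=-\log(1-\zeta^{-k}e^{-h})$. Define power series
$$\mathsf G(z,h)=\sum_{k=1}^{p-1}\Big[\frac{e^{kz\partial}-1}{1-e^{pz\partial}}\,\ell_k\Big]_0^h,\qquad\Delta(z)=\exp\sum_h\mathsf G(z,h).$$
Here $\partial$ differentiates $\ell_k$, the bracket is the value at $h$ minus the value at $0$, and the last sum runs over the Chern roots of $TX$. By construction,
$$\mathsf G(z,h+pz)-\mathsf G(z,h)=\log\frac{\prod_{k=1}^{p-1}(1-q^{-k}e^{-h})}{[p]_{e^{-h}}}.\tag{4.2}$$

**Proposition 4.5.** *For $g\in1+z\mathbb C[[z]]$,*
$$T(Q,q)\,\big(\Delta(z)\,g^{c_1/(pz)}\big)^{-1}p^\theta\approx T(gQ^p,q^{p^2}).$$

*Proof.* Let $\Psi$ multiply cohomology classes of degree $i$ by $p^i$. Work over a part of $I^1_d$ of virtual dimension $e$, where the invariant part of $\bar W$ has rank $e-n+1$. Proposition 3.5 and the identity $\prod_{\lambda^p=\bar\lambda}(1-\lambda^{-1}e^{-x})=1-\bar\lambda^{-1}e^{-px}$ give
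$$\operatorname{Td}_\gamma W=p^{-(e-n+1)}\,\Psi(\operatorname{Td}_{\bar\gamma}\bar W)\prod_{i=1}^d\frac{\Delta(\eta_i)_i}{\Delta(\eta_i)_{i-1}}.$$
The last factor comes from the sum in (3.3). Indeed, the additive class defined by $\ell_k$ sends a term $e^h\eta^s$ of a Chern character to $\eta^s\ell_k^{(s)}(h)$.

Put $z'=p^2z$. Then $1/(z-\eta_d)=p^2\,\Psi(1/(z'-\bar\xi_d))$. Moving $\Psi$ past $\operatorname{ev}_{1*}$ produces a factor $p^{e-n}$, and the virtual classes differ by $1/p$. All these powers of $p$ cancel, leaving
$$p^{-\theta}S^\zeta(Q,z)\,p^\theta=1+\sum_d\Big\langle\frac{\Pi_d}{z'-\xi_d}\Big\rangle^1_d\Big|_{Q\mapsto Q^p},\qquad\Pi_d=\prod_{i=1}^d\frac{\Delta'(\xi_i)_i}{\Delta'(\xi_i)_{i-1}},$$
where $\Delta'(z')=p^{-\theta}\Delta(z'/p^2)p^\theta$.

Lemma 4.2, with $F_d=\Pi_d/\Delta'(z')_d$, now gives $S^\zeta(Q,z)\Delta(z)^{-1}p^\theta\approx S^1(Q^p,z')$. We conclude by Lemma 4.3(2),(3) and the identity $p^\theta g^{-c_1/z'}=g^{-c_1/(pz)}p^\theta$. ∎

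## 5. Frobenius structures

### 5.1. Interpolating the Gamma class

Fix a rational $\varepsilon$ with $\frac1{p(p-1)}<\varepsilon<\frac1{p-1}$. Let $\mathbb D$ be the closed $p$-adic disc $\operatorname{val}(q-1)\ge\varepsilon$. The only roots of unity in $\mathbb D$ are the $p$-th roots. On $\mathbb D$ we have $\operatorname{val}(q^p-1)\ge p\varepsilon>\frac1{p-1}$. So $q^{ps}=\exp(s\log q^p)$ is analytic for $|s|\le\rho$, for some $\rho>1$. Put
$$v(q)=\frac{(q-1)^{p-1}-[p]_q}{p}\in\mathbb Z[q],\qquad g(q)=\frac{v(q)\,[p]_{q^p}}{(q-1)^{p-1}}.$$
Then $v(1)=-1$ and $g(\zeta)=1$. Let $\Gamma_p$ be Morita's Gamma function, and $\Gamma_p(TX)$ the multiplicative class defined by its Taylor series at $0$.

**Lemma 5.1.** *There is an analytic function $\hat{\mathsf G}(q,s)$ on $\mathbb D\times\{|s|\le1\}$ with $\hat{\mathsf G}(q,0)=0$ and $\hat{\mathsf G}(1,s)=\log\Gamma_p(ps)$, whose expansion at $q=\zeta e^z$ is $\mathsf G(z,pzs)+s\log g$ for every primitive $\zeta$.*

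*Proof.* Consider the analytic function
$$A(q,s)=v(q)\,\frac{[p]_{q^p}}{[p]_{q^{-ps}}}\prod_{k=1}^{p-1}\frac{1-q^{-k}q^{-ps}}{q-1}.$$
Take $\rho>1$ close to $1$. Modulo functions of norm less than $1$, the first factor is $-1$ and the second is $1$. The $k$-th term of the product is $k$, because $|1-q^{-ps}|=|s|\,|[p]_q|\,|q-1|$. By Wilson's theorem $|A-1|<1$, so $\log A=\sum a_i(q)s^i$ is analytic for $|s|\le\rho$.

With $B_i$ the Bernoulli polynomials, set
$$\hat{\mathsf G}=\sum_i a_i(q)\,\frac{B_{i+1}(s)-B_{i+1}(0)}{i+1}.$$
Bernoulli numbers have norm at most $p$, so this converges for $|s|\le1$. It satisfies $\hat{\mathsf G}(q,s+1)-\hat{\mathsf G}(q,s)=\log A$.

Now $A(1,s)=-\prod_k(k+ps)=\Gamma_p(ps+p)/\Gamma_p(ps)$. By (4.2), the series $\mathsf G(z,pzs)+s\log g$ also has difference $\log A$. Both claims therefore hold for $s\in\mathbb N$, and hence identically. ∎

### 5.2. Overconvergence

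Let $\varphi(Q^\beta)=(-1/p)^{|\beta|}Q^{p\beta}$. In the coordinates $Q^\beta/\pi^{|\beta|}$, this is the $p$-th power map. Define
$$\Phi=S\;\Gamma_p(TX)^{-1}p^{-\theta}\;\varphi(S)^{-1}.$$
By (2.1), $\partial_L\Phi=(L*)\Phi-p\,\Phi\,\varphi(L*)$, so $\Phi$ is a formal Frobenius structure.

**Theorem 5.2.** *Let $X$ be a closed monotone symplectic manifold and $p$ an odd prime. For every $\kappa>\frac{2p-1}{p^2(p-1)}$ there is a constant $C$ such that the coefficient of $Q^\beta$ in $\Phi^{\pm1}$ has valuation at least $-\kappa|\beta|-C$. In particular, one can take $\kappa<\frac1{p-1}$.*

*Proof.* Put $q'=q^{p^2}$, and define
$$N(q)=\exp\Big(-\sum_h\hat{\mathsf G}\Big(q,\frac{(q-1)h}{\log q^p}\Big)\Big)\Big(\frac{p(q-1)}{q'-1}\Big)^\theta,\qquad U=\tilde T(Q,q)\,N(q)\,\tilde T\Big(\frac{v(q)}{[p]_q}Q^p,\,q'\Big)^{-1}.$$
The coefficients $U_\beta(q)$ are meromorphic on $\mathbb D$, with poles only at primitive $p$-th roots of unity. Lemma 5.1 and Proposition 4.4 give $U|_{q=1}=\Phi$.

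Put $Q_1=(q-1)Q$, and note that $(q'-1)v/[p]_q=g\,(q-1)^p$. Near $\zeta$, Lemma 5.1 then gives
$$U=(q-1)^\theta\Big[T(Q_1,q)\big(\Delta\,g^{c_1/(pz)}\big)^{-1}p^\theta\,T(gQ_1^p,q')^{-1}\Big](q'-1)^{-\theta}.$$
The bracket is regular by Proposition 4.5. Hence $[p]_q^{\,n}\,U_\beta(q)$ is analytic on $\mathbb D$ for every $\beta$. We estimate it on the circle $\operatorname{val}(q-1)=\varepsilon$.

On this circle, $\operatorname{val}\mathrm{Cyc}_p(q)=(p-1)\varepsilon$ and $\operatorname{val}\mathrm{Cyc}_{p^k}(q)=1$ for $k\ge2$. Also $\operatorname{val}\mathrm{Cyc}_{p^k}(q')=1$ for $k\ge1$. All other $\mathrm{Cyc}_m$ with $m\ge2$ are units. Put
$$\kappa_\varepsilon=\frac{(p-1)\varepsilon}p+\frac1{p(p-1)}.$$
By Proposition 4.4, the terms with $|\beta|=d$ in the first factor of $U$ have valuation at least $-\kappa_\varepsilon d-O(\log(d+2))$. The terms with $|\beta|=pd$ in the last factor have valuation at least
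$$-d(p-1)\varepsilon-\frac d{p-1}-O(\log(d+2))=-\kappa_\varepsilon\,pd-O(\log(d+2)).$$
The middle factor is bounded on the circle. The maximum principle gives
$$\operatorname{val}U_\beta(1)\ge-\kappa_\varepsilon|\beta|-O(\log(|\beta|+2)).$$
As $\varepsilon$ decreases to $\frac1{p(p-1)}$, the number $\kappa_\varepsilon$ tends to $\frac{2p-1}{p^2(p-1)}$. The same argument applies to $U^{-1}$. ∎

**Corollary 5.3.** *Conjecture 1.2 of [BPS] holds. The Frobenius structure on $t\partial_t+c_1*_{\pi t}$ with constant term $\Gamma_p(TX)p^{-\theta}$ converges for $|t|<p^{(p-1)/p^2}$.*

*Proof.* Substitute $Q^\beta=(-\pi t)^{|\beta|}$, conjugate by $(-1)^\theta$, and use $\Gamma_p(-h)=\Gamma_p(h)^{-1}$. ∎

## 6. Weights and the Lefschetz property

### 6.1. Purity

Let $\chi$ be a character of $H_2$ of order dividing $p^f-1$. Let $L\in H^2(X;\mathbb Z)$ be non-negative on $\mathsf{Eff}$. Substitute
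$$Q^\beta=\chi(\beta)\,\pi^{|\beta|}\,t^{L\cdot\beta}$$
in the connection $t\partial_t-L*$ and in $\mathsf F=\Phi\,\varphi(\Phi)\cdots\varphi^{f-1}(\Phi)$.

Since $\mathsf{Eff}$ is finitely generated, $L\cdot\beta=O(|\beta|)$ on it. By Theorem 5.2, $\mathsf F^{\pm1}$ converges on a disc of radius greater than $1$. We obtain an $F$-isocrystal $\mathcal E(\chi,L)$ of the form considered in (F2), in which $A(0)$ is cup product with $L$. The matrix $\mathsf F(1)$ does not depend on $L$.

**Definition 6.1.** The manifold $X$ is *pure at* $(p,\chi)$ if all eigenvalues of $\mathsf F(1)$ have weight $-n$. It is *pure* if this holds for some $(p,\chi)$.

By (F1), if $X$ is pure at $(p,\chi)$, then every $\mathcal E(\chi,L)$ is pure of weight $-n$.

**Proposition 6.2.** *Suppose $X$ is pure, and $L\in H^2(X;\mathbb Z)$ is positive on $\mathsf{Eff}\setminus0$. Then $L^i:H^{n-i}\to H^{n+i}$ is an isomorphism whenever $n-i$ is even.*

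*Proof.* Here $\mathsf F(0)=(\Gamma_p(TX)^{-1}p^{-\theta})^f$. It preserves $H^{\ge2j}$ and acts on the graded piece $H^{2j}$ with weight $-2j$. By (F2), the $i$-th step of the monodromy filtration of $L$ is the sum of the generalised eigenspaces of weight at most $-n+i$. This is $H^{\ge n-i}$. The claim is now the defining property of the monodromy filtration. ∎

### 6.2. Semisimple quantum cohomology

Assume that quantum cohomology is generically semisimple. Characters of finite order are Zariski dense, so we can choose one, $\chi$, at which the algebra is semisimple. Let $E$ be the operator $c_1*$ at $Q^\beta=\chi(\beta)$.

On $V=\bigwedge^rH$, let $E$, $\theta$, $c_1$ and $c_1*$ act as derivations, and let $S$ and $\mathsf F$ act by exterior powers. The operator $E$ is diagonalisable on $V$. By Lemma 2.1, the diagonal block of $\theta$ on each eigenspace is the scalar $rn/2$.

Choose an odd prime $p$, not dividing the order of $\chi$, with two properties. The matrix $E$ is $p$-integral, and for each $r$ the differences of its distinct eigenvalues on $\bigwedge^rH$ are $p$-adic units. All large primes qualify.

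Put $y=\pi t$ and $Q^\beta=\chi(\beta)y^{|\beta|}$. Proposition 4.4 at $q=1$ shows that $S^{\pm1}$ converges for $|t|<1$. The grading gives
$$y^\theta\,(y\partial_y-c_1*)\,y^{-\theta}=y\partial_y-\theta-yE.\tag{6.1}$$

**Lemma 6.3.** *Let $0\ne w_0\in V$ satisfy $c_1w_0=0$, and let $|a|\le1$. If $e^{-ay}Sw_0$ converges on a disc $|t|<\rho$ with $\rho>1$, then all homogeneous components of $w_0$ have degree at most $rn/2$.*

*Proof.* Changing $a$ by a number of norm less than $1$ preserves the hypothesis. So we may assume that every non-zero eigenvalue of $E-a$ is a unit. Write $V=V'\oplus V''$ for the kernel and image of $E-a$. By (6.1), the coefficients of $y^\theta e^{-ay}Sw_0=\sum v_my^m$ satisfy
$$(m-\theta)v_m=(E-a)v_{m-1}.\tag{6.2}$$
We first show that this series is a polynomial.

Put $m_0=rn$ and $b_m=(E-a)v_m\in V''$. For $m>m_0$ we have $b_m=B_mb_{m-1}$, where $B_m=(E-a)(m-\theta)^{-1}|_{V''}$. Let $\mathsf B_N=B_N\cdots B_{m_0+1}$. Jacobi's formula for complementary minors gives
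$$\det B_m=\det\big((E-a)|_{V''}\big)\,\frac{(m-rn/2)^{\dim V'}}{\det(m-\theta)}.$$
Since $|N!|=|\pi|^{N+o(N)}$, and likewise for products of consecutive half-integers,
$$|\det\mathsf B_N|=|\pi|^{-N\dim V''+o(N)}.$$

We also have $\|\mathsf B_N\|\le|\pi|^{-N+o(N)}$. To see this, solve (6.2) for $m>m_0$ starting from an arbitrary vector $\tilde v_{m_0}$. Put $\tilde w=y^{-\theta}\sum_{m\ge m_0}\tilde v_my^m$. Then $(y\partial_y-c_1*+ay)\tilde w$ is a polynomial. So $(y\partial_y-c_1)(e^{ay}S^{-1}\tilde w)$ converges for $|t|<1$. The norms of $(m-c_1)^{-1}$ grow at most polynomially, so $\tilde w$ converges for $|t|<1$ too. This is the stated bound.

Cramer's rule now gives $\|\mathsf B_N^{-1}\|\le|\pi|^{N+o(N)}$. By hypothesis $|\pi^Nb_N|$ decays exponentially. Hence $b_{m_0}=\mathsf B_N^{-1}b_N$ is zero, and $v_m=0$ for $m>m_0$.

Let $m_1$ be the degree of the polynomial. Equation (6.2) for $m_1+1$ shows that $v_{m_1}\in V'$. Projecting the equation for $m_1$ to $V'$ gives $m_1=rn/2$. Finally, the component of $w_0$ of degree $j$ is the component of $v_j$ of degree $j$. It vanishes for $j>m_1$. ∎

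**Theorem 6.4.** *If the small quantum cohomology of $X$ is generically semisimple, then $X$ is pure.*

*Proof.* Take $(p,\chi)$ as above, and let $\mathcal E=\mathcal E(\chi,c_1)$. In the frame (6.1), the matrix of $d/dt$ is $\theta/t+\pi E$. For large $|t|$ its norm is at most $|\pi|$, so the Taylor series of solutions have radius at least $1$. By (F3), $R(\rho)\ge1$ for all $\rho\ge1$. Moreover, the gauge transformation $S$ shows that $\mathcal E$ is unipotent at $0$. Both properties pass to exterior powers and to subobjects.

Let $\mathcal W\subset\mathcal E$ be the first step of the filtration (F1), of rank $r$ and weight $w_{\min}$. Then $\det\mathcal W\subset\bigwedge^r\mathcal E$ has a generator $w$ as in (2.3).

On an annulus just inside the unit circle, $S^{-1}e^{\pi at}w$ is a Laurent series annihilated by $t\partial_t-c_1$. As $c_1$ is nilpotent, this series is a constant $w_0\neq0$ with $c_1w_0=0$. Thus $w=e^{-ay}Sw_0$, and Lemma 6.3 applies.

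We have $\mathsf F(t)=S(t)\mathsf F(0)S(t^{p^f})^{-1}$, so (2.3) says that $\mathsf F(0)w_0=cw_0$. It follows that $c=p^{-fj}$, where $j$ is the lowest degree occurring in $w_0$. Therefore
$$r\,w_{\min}=-2j\ge-rn.$$
On the other hand, (F2) and Poincaré duality show that $\det\mathcal E$ has weight $-2\operatorname{tr}(\theta|_H)=-n\dim H$. So the weights of $\mathcal E$ have average $-n$, and the least of them is at least $-n$. They all equal $-n$. ∎

### 6.3. Circle actions

Now let $X$ carry a Hamiltonian circle action with isolated fixed points. Its small quantum cohomology need not be semisimple, so we pass to a bundle with fibre $X$.

Let $Y$ be the symplectic quotient of $X\times\mathbb C^{k+1}$ by the diagonal circle, at the level for which the equivariant symplectic class equals the equivariant first Chern class. For large $k$ this level set avoids $X\times\{0\}$. Then $Y\cong X\times_{S^1}S^{2k+1}$ is a smooth monotone manifold fibred over $\mathbb P^k$.

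Let $\tau$ be the pullback of the hyperplane class, and $\iota:X\to Y$ the inclusion of a fibre. By Morse theory $X$ has only even cells. Hence $H^*(Y)=H^*_{S^1}(X)/\tau^{k+1}$ is free over $\mathbb Q[\tau]/\tau^{k+1}$, and its quotient by $\tau$ is $H^*(X)$. A fixed point splits $H_2(Y)$ as $H_2(X)\oplus\mathbb Z$. We write $Q_0$ for the additional Novikov variable.

Raising the level deforms the symplectic form to one taming an almost complex structure for which $Y\to\mathbb P^k$ is holomorphic. So $\tau$ is non-negative on $\mathsf{Eff}(Y)$, and curves with $\tau\cdot\beta=0$ lie in fibres. Consequently, at $Q_0=0$, the operator $\tau*$ is cup product and $\iota^*$ is a homomorphism of quantum rings.

**Lemma 6.5.** *For large $k$, the small quantum cohomology of $Y$ is generically semisimple.*

*Proof.* Let $\Bbbk$ be the fraction field of $\mathbb Q[H_2(X)]$, and let $\mathcal A$ be the quantum cohomology of $Y$ over $\Bbbk[[Q_0]]$. It suffices to show that $\mathcal A$ is reduced.

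Write $\tau^{*(k+1)}=Q_0\sigma$. The image of $\sigma$ in $\mathcal A/(\tau,Q_0)=QH^*(X;\Bbbk)$ is the restriction of the coefficient of $Q_0$ in $\tau*\tau^k$. By the divisor axiom, its pairing with a class $a$ is given by the invariants $\langle\tau^k,\iota_!a\rangle$ in base degree one.

These count curves meeting two given fibres, and such curves lie over the line joining two points of $\mathbb P^k$. The normal directions to the line contribute $H^*(\mathbb P^1,\mathcal O(-1))^{k-1}=0$ to the deformation theory. So we are counting sections over that line, as in [LM, §4.2]. Thus the image of $\sigma$ is the Seidel element of a Hamiltonian loop, which is invertible [Se]. Hence $\sigma$ is a unit.

It follows that $(\tau^{*(k+1)})=(Q_0)$. So $\mathcal A$ is $\tau$-adically complete and free of finite rank over $\Bbbk[[\tau]]$. Modulo $\tau^{k+1}$, its discriminant over $\Bbbk[[\tau]]$ is that of the fibrewise quantum product. The term of the latter which is constant in the Novikov variables is the discriminant of $H^*_{S^1}(X)$ over $\mathbb Q[\tau]$. By the localisation theorem this is non-zero, since the fixed points are isolated. It is independent of $k$, and so remains non-zero modulo $\tau^{k+1}$ for large $k$. Therefore $\mathcal A$ is reduced. ∎

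**Theorem 6.6.** *If $X$ admits a Hamiltonian circle action with isolated fixed points, then $X$ is pure.*

*Proof.* By Lemma 6.5 and Theorem 6.4, $Y$ is pure at some $(p,\chi)$. So $\mathcal E_Y(\chi,\tau)$ is pure of weight $-(n+k)$. All Jordan blocks of $\tau$ have size $k+1$, so the $k$-th graded piece of its monodromy filtration is $H^*(Y)/\tau=H^*(X)$. By (F2), $\mathsf F_Y(0)$ acts on this quotient with weight $-n$.

Setting $t=0$ in $\mathcal E_Y(\chi,\tau)$ means setting $Q_0=0$, and $Q^\beta=\chi(\beta)\pi^{|\beta|}$ for $\beta\in H_2(X)$. At $Q_0=0$ we have $\iota^*S_Y=S_X\iota^*$, because both sides satisfy the same recursion from (2.1) and have the same constant term. Also $\iota^*\Gamma_p(TY)=\Gamma_p(TX)$. Hence $\iota^*\Phi_Y=\Phi_X\iota^*$ at $Q_0=0$. The operator induced by $\mathsf F_Y(0)$ on $H^*(X)$ is therefore $\mathsf F_X(1)$, for the character $\chi|_{H_2(X)}$. ∎

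### 6.4. The Lefschetz theorem

**Theorem 6.7.** *Let $(X,\omega)$ be a closed connected monotone symplectic manifold. Suppose that it admits a Hamiltonian circle action with isolated fixed points, or that its small quantum cohomology is generically semisimple. Then $\omega$ has the hard Lefschetz property. So does every symplectic form which is deformation equivalent to $\omega$ and has rational cohomology class.*

*Proof.* The odd cohomology vanishes. In the first case this follows from Morse theory. In the second, as in [HMT], the quantum product of two odd classes is a nilpotent even class, hence zero, so their Poincaré pairing vanishes.

By Theorems 6.4 and 6.6, $X$ is pure. A form deformation equivalent to $\omega$ has the same operators $A_\beta$, so its class is positive on $\mathsf{Eff}\setminus0$. Apply Proposition 6.2 to a positive integral multiple of this class. ∎

**Corollary 6.8.** *Let a closed connected symplectic manifold carry a Hamiltonian circle action with isolated fixed points. If it is monotone, and in particular if $b_2=1$, then it has the hard Lefschetz property and satisfies (1.1).*

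*Proof.* Only the implication from $b_2=1$ needs proof. Write $c_1=\kappa[\omega]$. This equality lifts to equivariant cohomology. So the sum of the isotropy weights at a fixed point is a constant minus $\kappa$ times the moment map. The sum is positive at the minimum and negative at the maximum. Hence $\kappa>0$, and we rescale $\omega$. ∎
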